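\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{Th}{Theorem}
\newtheorem{Lemma}{Lemma}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\renewcommand{\L}{\mathbb L}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\numberwithin{equation}{section}

\begin{document}

\title{Adaptive density estimation: the exact price of the curse of support}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When a smooth density on $\R^d$ is estimated without any assumption on its support, minimax rates slow down in a whole region of parameters, called the tail zone. We determine the exact asymptotics of the minimax risk, constant included, for every $\L_q$-loss and every isotropic H\"older, Sobolev or Nikolskii ball of this zone with integrability index $p>1$. Unlike in Pinsker's theorem, the limit problem is not Gaussian. The constant is the largest Bayes risk per observed point in the estimation of a Poisson intensity. For each loss, we build one estimator that attains this constant on all these balls at once, without knowing the regularity, the radius or the support. It learns from the sample how to interpret local configurations of points, and this step satisfies an oracle inequality with constant one for all densities. Finally, we prove that no kernel estimator attains the constant on H\"older balls under the quadratic loss.
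\end{abstract}

\section{Introduction}

The subject of this paper is the estimation of a density on $\R^d$ about whose support nothing is known. We want to know exactly what this ignorance costs, and which procedure pays no more than this cost.

Let us first recall what is known about rates. On a fixed compact set, a density with regularity $\al$ in $\L_p$, $p\ge2$, is estimated at the rate $n^{-2\al/(2\al+d)}$ for the squared $\L_2$-loss. Juditsky and Lambert-Lacroix (2004) found slower rates for H\"older balls on the real line. Reynaud-Bouret, Rivoirard and Tuleau-Malot (2011) showed that, on Besov balls with $p>2$, the rate becomes $n^{-\al/(\al+1-1/p)}$ up to a logarithm, and named this phenomenon the curse of support. Goldenshluger and Lepski (2014) located it in every dimension and for every $\L_q$-loss. In the isotropic case, it occurs in the \emph{tail zone}
\begin{equation}\label{tail}
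1<q<\frac{2\al+d}{\al+d/p}.
\end{equation}
Their upper bound was refined by Lepski and Willer (2019), and both contain logarithmic factors. Bounds of the right order for $p=q$ are due to Hasminskii and Ibragimov (1990) and, adaptively, to Goldenshluger and Lepski (2011). For $q\le2$, the oracle inequality of the latter paper also gives the right order when $p>q$, by interpolation.

Outside the tail zone, much finer results exist. Following Pinsker (1980), the exact constant on $\L_2$-Sobolev balls was found by Efromovich and Pinsker (1982) and, on the real line, by Golubev (1992) and Schipper (1996); see also Rigollet (2006). Korostelev and Nussbaum (1999) treated the sup-norm. In the white noise model, Donoho and Johnstone (1998) expressed the minimax risk on Besov bodies as a maximal Bayes risk, and Zhang (2005) attained it adaptively by empirical Bayes. All these results concern Gaussian or locally Gaussian experiments. In the tail zone, the hardest densities are so spread out that a window of the optimal size contains a bounded number of observations. The Gaussian approximation then fails, and to our knowledge no exact constant was known at any point of (\ref{tail}).

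Now let us turn to compound decisions. The same spreading creates a very large number of small problems of the same kind, one per window. Since Robbins (1951) and Good (1953), it is known that the best rule for such a collection can be learnt from the collection itself. This idea underlies the competitive estimators of discrete distributions of Orlitsky and Suresh (2015) and Valiant and Valiant (2016), and the universal denoiser of Weissman et al.\ (2005). Three difficulties arise for densities. The number of windows is infinite. Their size is unknown. Above all, a smoothness constraint ties neighboring windows together, so that it is not clear that a local rule can be minimax.

Our main result is that, throughout (\ref{tail}) and for $p>1$, the minimax risk is equivalent to an explicit power of $n$ times the value of a Bayesian problem for Poisson processes, and that one adaptive estimator attains it. For $q=2$, adaptation alone could be obtained by aggregating minimax estimators, as in Rigollet and Tsybakov (2007). For other losses, the general procedures of Devroye and Lugosi (1996) and Goldenshluger (2009) lose a constant factor.

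The estimator and its oracle inequality are presented in Section 2. Section 3 gives the exact asymptotics and the adaptation result. In Section 4, we show that kernel methods miss the constant. The appendices contain the analytical tools and the proofs.

\section{Our method}

We observe an $n$-sample $X_1,\dots,X_n$ of density $f$ on $\R^d$, and the loss is $\|\cdot\|_q^q$ with $1<q<\infty$. Fix an integer $r_0\ge1$, the largest regularity to which we adapt. Let $\D_j$ be the set of dyadic cubes of side $2^{-j}$, and $\Pi_j$ the orthogonal projection on the functions that are polynomials of degree less than $r_0$ on each of them. Each cube $Q$ carries a vector $\Psi_Q$ of piecewise polynomial wavelets, with $|\Psi_Q|\le\one_Q$ and
\begin{equation}\label{dec}
(\Pi_{j+1}-\Pi_j)f=c_\Psi\sum_{Q\in\D_j}|Q|^{-1}\Big\langle\int f\Psi_Q,\Psi_Q\Big\rangle
\end{equation}
(see Appendix A). We set $j_n=\lceil d^{-1}\log_2n\rceil$. The method uses a large constant $C_0$, depending only on $d$ and $r_0$, and integers $t=t_n$ tending slowly to infinity.

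\begin{itemize}
\item[\bf Step 0] Draw two independent Poisson variables with means $n_1=n/t$ and $n_2=n(1-2/t)$, and form two disjoint subsamples of these sizes. If the sample is too small for this, return $0$. Step 2 uses the first subsample, and Steps 1 and 3 use the second.

\item[\bf Step 1] \emph{Pilot.} Let $N_Q$ be the number of points in $Q$ and $\hat\beta_Q=\sum_i\Psi_Q(X_i)$. Say that $Q$ is retained at $\tau$ if
$$|\hat\beta_Q|>\eta(\tau,N_Q):=C_0\sqrt{N_Q\big(\tau+\log^2(2+N_Q)\big)}.$$
For $j\ge0$, let $\hat\tau_j$ be the smallest integer $\tau\ge\tau_j^0:=1+(j-j_n)_+^2$ at which at least $ne^{-\tau}$ cubes of $\D_j$ are retained. Put $\tilde\beta_Q=\hat\beta_Q$ if $Q\in\D_j$ is retained at $\hat\tau_j$, and $\tilde\beta_Q=0$ otherwise. If there is no such $\tau$, then $\hat\tau_j=\infty$ and nothing is retained. Define
$$\hat f^0=\Pi_0\Big(\frac1{n_2}\sum_i\delta_{X_i}\Big)+\frac{c_\Psi}{n_2}\sum_{j\ge0}\sum_{Q\in\D_j}|Q|^{-1}\langle\tilde\beta_Q,\Psi_Q\rangle .$$
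The pilot is $\hat f=(\hat f^0-u)_+$, where $u\geq0$ is the smallest number such that $\int\hat f\le1$.

\item[\bf Step 2] \emph{Scale.} Let $W_j$ be the sum of $\langle\Psi_Q(X),\Psi_Q(X')\rangle$ over the cubes $Q\in\D_j$ that contain exactly two points $X,X'$. Let $J$ be the largest $j\in\{0,\dots,j_n\}$ with $W_j\ge n/t^3$, or $0$ if there is none. Put $h=2^{-J}$.

\item[\bf Step 3] \emph{Patterns.} Cut $\R^d$ into \emph{blocks} of side $2^{t^3}h$, along a grid whose origin $U$ is uniform on $[0,2^{t^3}h)^d$. Cut each block into $k=2^{d(t^3+t^6)}$ \emph{cells} of side $2^{-t^6}h$. The \emph{core} of a block consists of its points at distance at least $2^{t^3-t^2}h$ from its boundary. The \emph{pattern} $Y_b\in\N^k$ of block $b$ lists the numbers of points in its cells, and $|Y_b|$ is their sum. Put $K=2^{t^2+dt^3}$, and let $\cS$ be the union of the cores of the blocks with $|Y_b|\le K$.

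For $y\ne0$ and a measure $G$ on $\R_+^k$, set
$$M(y)=\#\{b:Y_b=y\},\qquad M_G(y)=\int P_\mu(y)\,dG(\mu),\qquad P_\mu(y)=\prod_{i=1}^ke^{-\mu_i}\frac{\mu_i^{y_i}}{y_i!}.$$
Enumerate the finitely supported measures with rational atoms and weights such that $\int|\mu|\,dG\le n$, where $|\mu|=\sum_i\mu_i$. Let $\hat G$ be the first one for which $\sup_{y\neq0}|M_G(y)-M(y)|$ is within $1$ of its infimum. Put $\hat\rho(0)=0$ and, for $y\ne0$, let $\hat\rho_i(y)$ be the smallest minimizer of
$$s\in[0,K]\longmapsto\int|s-\mu_i|^qP_\mu(y)\,d\hat G(\mu).$$
A \emph{rule} is any map $\rho:\N^k\to[0,K]^k$ with $\rho(0)=0$. It defines the function $f_\rho$ equal to $\rho_i(Y_b)/(n_2|\mathrm{cell}|)$ on the $i$th cell of block $b$. Let $\check f_J=f_{\hat\rho}$ on $\cS$ and $\check f_J=\hat f$ elsewhere.

\item[\bf Step 4] \emph{Safeguard.} Return $\tilde f_n=\check f_J$ if $\|\check f_J-\hat f\|_q^q\le\big(2^{td/2}/(nh^d)\big)^{q-1}$, and $\tilde f_n=\hat f$ otherwise.
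\end{itemize}

Step 1 uses random thresholds as in Reynaud-Bouret et al.\ (2011). Their factor $\log n$ is replaced by a false discovery rule in the spirit of Abramovich et al.\ (2006), in which $n$ stands in for the infinite number of coefficients. Step 2 finds the finest scale at which regions with few points show some structure. Step 3 is a minimum distance empirical Bayes rule (see Deely and Kruse, 1968), applied to whole configurations of points. It never counts the empty blocks, and the support plays no role in it. Step 4 is a comparison of Lepski's type. The randomization can be removed by averaging over it, since the loss is convex.

From now on we extend the sample to an infinite sequence, so that the two subsamples are independent Poisson processes with intensities $n_1f$ and $n_2f$. The effect of the exception in Step 0 is checked at the end of the proof of Theorem \ref{upper}.

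\subsection{Oracle inequalities}

Our oracle knows $f$ and may use any rule, linear or not. Its only constraint is to use the same rule in every block. Let $\bar f$ be the function obtained by averaging $f$ on each cell.

\begin{Th}\label{oracle}
There is a sequence $t_n\to\infty$, with $t_n\le\log\log n$ and depending only on $d$, such that the following holds for all $n\ge n_0(d)$. For every density $f$, every $q\in(1,t_n]$ and all fixed values of $J$ and $U$,
$$\E\int_\cS|f_{\hat\rho}-\bar f|^q\le\inf_\rho\,\E\int_\cS|f_\rho-\bar f|^q+2^{-t_n^2}(nh^d)^{1-q},$$
where the infimum is taken over all rules.
\end{Th}

The leading constant is one, and nothing is assumed on the support, the boundedness or the regularity of $f$. Since $(nh^d)^{1-q}$ is the order of the risk when windows of side $h$ contain about one point, the remainder is negligible precisely where the curse of support acts.

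\subsection{Calibration issues}

We use the sequence of Theorem \ref{oracle} throughout. Neither this sequence nor $C_0$ depends on a class of densities, and the loss enters only through $\hat\rho$ and Step 4. The sequence given by the proof grows extremely slowly. The method is therefore an asymptotic construction, and we do not claim that it is practical with these tuning parameters.

\section{The price of the support from a minimax point of view}

Let $1\le r\le r_0$ be an integer, $0<\al\le r$, $1<p\le\infty$ and $1/p'=1-1/p$. With $\Delta_ug=g(\cdot+u)-g$, we set
$$[g]=\sup_{u\ne0}|u|^{-\al}\|\Delta_u^rg\|_p,\qquad \F=\{f\text{ density on }\R^d:\ [f]\le L\}.$$
For $p=\infty$, this is a H\"older or Zygmund ball. For $\al<r$, it is a ball of the Nikolskii--Besov space $\mathcal B^\al_{p,\infty}$. For $\al=r$, it is a Sobolev ball, which for $d=1$ is $\{\|f^{(r)}\|_p\le L\}$. Its elements need not be bounded. The critical height and the critical scale of $\F$ are
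$$\delta_n=\Big(\frac{L^d}{n^\al}\Big)^{\frac1{\al+d/p'}},\qquad a_n=(n\delta_n)^{-1/d}.$$

Let us describe the limit problem. A \emph{prior} $\pi$ is a finitely supported probability on the nonnegative, bounded, compactly supported functions on $\R^d$. We draw $\la$ from $\pi$ and observe a Poisson process $\cN$ with intensity $\la$. The Bayes risk is
$$B(\pi)=\inf_T\E\|T(\cN)-\la\|_q^q .$$
We say that $\pi$ is \emph{admissible at level} $m>0$ if
$$\E\int\la\le m\qquad\text{and}\qquad\|\Delta_u^r\la\|_{\L_p(\pi\otimes dx)}\le m^{1/p}|u|^\al\quad\text{for all }u.$$
Then we define
\begin{equation}\label{const}
C^*=C^*(d,\al,r,p,q)=\sup\Big\{\frac{B(\pi)}m:\ \pi\text{ is admissible at level }m\Big\}.
\end{equation}
For $p=\infty$, this is the largest Bayes risk per expected point among the priors carried by the unit ball $\{[\la]\le1\}$. We first state the upper bound.

\begin{Th}\label{upper}
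Assume (\ref{tail}). For every $L>0$,
$$\limsup_{n\to\infty}\ \delta_n^{1-q}\sup_{f\in\F}\E\|\tilde f_n-f\|_q^q\le C^*.$$
\end{Th}

The next result shows that no estimator does better, even one that knows $\F$.

\begin{Th}\label{lower}
Assume (\ref{tail}). Then $0<C^*<\infty$ and, for every $L>0$,
$$\lim_{n\to\infty}\ \delta_n^{1-q}\ \inf_{g_n}\ \sup_{f\in\F}\E\|g_n-f\|_q^q=C^*,$$
where the infimum is taken over all estimators. Hence $\tilde f_n$ is asymptotically minimax, with the exact constant, simultaneously for all $(\al,r,p,L)$ with $\al\le r\le r_0$ and $p>1$ that satisfy (\ref{tail}).
\end{Th}

For $d=1$ and $q=2$, condition (\ref{tail}) reads $p>2$, which is the case considered by Reynaud-Bouret et al.\ (2011). We obtain
$$\inf_{g_n}\sup_{f\in\F}\E\|g_n-f\|_2^2\ \sim\ C^*\,L^{\frac1{\al+1-1/p}}\;n^{-\frac{\al}{\al+1-1/p}} .$$
In particular, the logarithm about which these authors asked is not needed, and adaptation does not even cost a constant factor. The densities used in the lower bound are $O(\delta_n)$ uniformly, so the result is unchanged if a fixed bound on $\|f\|_\infty$ or $\|f\|_p$ is added to the definition of $\F$.

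Let us explain why (\ref{const}) appears. In the unit of length $a_n$, the sample is essentially a Poisson process with intensity $\la=na_n^df(a_n\cdot)$. The constraints become $\int\la=n$ and $[\la]\le n^{1/p}$, and the loss becomes $\delta_n^{q-1}n^{-1}\|\hat\la-\la\|_q^q$. Mass, regularity and loss are thus all counted per point. Since space is unlimited, independent copies of any admissible prior can be laid side by side, and this gives the lower bound. The converse rests on two facts. Regions of high intensity contribute nothing under (\ref{tail}). The rest of any density of $\F$ can be cut into pieces that form an admissible prior, at no asymptotic cost in regularity. The Bayes rule of this prior is then a competitor in Theorem \ref{oracle}.

We have no closed form for $C^*$. The boundary of the tail zone, the case $p=1$ and anisotropic balls are not treated here.

\section{The price of the support for kernel methods}

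In Pinsker's theorem, a linear estimator attains the constant. Under the quadratic loss, kernel estimators also attain the rate $\delta_n$ on H\"older balls, so one may wonder whether Step 3 is needed.

\begin{Th}\label{kernel}
Let $p=\infty$ and $q=2$. For all $d$, $\al\le r$ and $L$,
$$\liminf_{n\to\infty}\ \delta_n^{-1}\inf_{\kappa\in\L_2}\ \sup_{f\in\F}\E\Big\|\frac1n\sum_{i=1}^n\kappa(\cdot-X_i)-f\Big\|_2^2>C^*.$$
\end{Th}

The infimum covers all kernels and all deterministic bandwidths, chosen with full knowledge of $n$ and $\F$. The reason for the gap is that a Bayes estimator stays in the H\"older ball, whereas a kernel estimator leaves it each time several points fall close together. In the tail zone, such clusters involve a positive fraction of the sample.

\appendix
\section{Analytical tools}

\paragraph{Wavelets.} We use the basis of Alpert (1993). Take an orthogonal basis of the range of $\Pi_1-\Pi_0$ on $[0,1)^d$, whose elements have a common squared norm $1/c_\Psi$. Choose this norm so that the vector $\Psi$ of these functions satisfies $|\Psi|\le1$. Then $\Psi_Q$ is $\Psi$ transported to $Q$, without normalization, and (\ref{dec}) holds. By equivalence of norms in finite dimension, for $1\le s\le\infty$,
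\begin{equation}\label{equiv}
\Big\|\sum_{Q\in\D_j}|Q|^{-1}\langle v_Q,\Psi_Q\rangle\Big\|_s\asymp2^{jd(1-1/s)}\Big(\sum_Q|v_Q|^s\Big)^{1/s}.
\end{equation}
Whitney's inequality (see DeVore and Popov, 1988) gives, for any origin of the grid,
\begin{equation}\label{whitney}
\|g-\Pi_jg\|_p\le C[g]2^{-j\al}.
\end{equation}
Condition (\ref{tail}) implies $d(1/p-1/q)<\al$. Hence $\|(\Pi_{j+1}-\Pi_j)f\|_q$ decreases geometrically, uniformly on $\F$. This follows from (\ref{equiv}) if $p\le q$, and by interpolation with $\L_1$ if $p>q$. So $\F$ is bounded in $\L_q$, and $\Pi_jf\to f$ in $\L_q$.

\paragraph{Smoothing.} Let $\varphi$ be a smooth density supported by the ball of radius $1/r$, and $\varphi_s=s^{-d}\varphi(\cdot/s)$. The identity $g-\zeta_s*g=(-1)^r\int\varphi(v)\Delta^r_{sv}g\,dv$ defines a smooth kernel $\zeta_s=s^{-d}\zeta(\cdot/s)$ supported by the ball of radius $s$. For any integer $m\ge0$ and any $\al'\in[0,m]$ with $\al'<\al$,
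\begin{equation}\label{smooth}
\|\Delta_u^m(g-\zeta_s*g)\|_p\le C[g]\,|u|^{\al'}s^{\al-\al'}.
\end{equation}
For $m=0$ this is immediate. In general, write $g-\zeta_s*g$ as the sum over $v=s,s/2,s/4,\dots$ of
$$\zeta_{v/2}*g-\zeta_v*g=\zeta_{v/2}*(g-\zeta_v*g)-\zeta_v*(g-\zeta_{v/2}*g).$$
Applying $\Delta_u^m$ to the outer kernels bounds each term by $C[g]v^\al\min(1,|u|/v)^m\le C[g]|u|^{\al'}v^{\al-\al'}$, and (\ref{smooth}) follows.

\paragraph{Poisson processes.} Let $\cN$ have an intensity of total mass $\mu$, let $|\phi|\le1$, and let $\xi$ be the centered version of $\int\phi\,d\cN$. We use the following standard bounds, for $v>0$ and $m\ge1$:
$$\P(|\cN|\le\mu/2)\le e^{-\mu/8},\qquad\P\big(|\xi|\ge\sqrt{2\mu v}+v/3\big)\le2e^{-v},\qquad\E|\xi|^m\le C_m\big(\mu+\mu^{m/2}\one_{\mu>1}\big).$$
We also use that the total variation distance between two Poisson processes is at most the $\L_1$-distance between their intensities.

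\section{Proofs}

We write $a=a_n$ and $\delta=\delta_n$, so that $La^{\al+d/p'}=n^{-1/p'}$. Except in Section \ref{prooforacle}, the positive constants $c,C$ depend only on $d,r_0,\al,r,p,q,L$, and $o(\cdot)$ is uniform on $\F$. Sums of $p$th powers are read as suprema when $p=\infty$.

\subsection{Proof of Theorem \ref{oracle}}\label{prooforacle}

Fix $t$, hence $k$ and $K$, and let $C_t$ denote constants depending only on $t$ and $d$. The $Y_b$ are independent with laws $P_{\mu_b}$, and $\sum_b|\mu_b|\le n$. Put $G=\sum_b\delta_{\mu_b}$. Since $\E M(y)=M_G(y)$,
$$\E\sup_{y\ne0}|M(y)-M_G(y)|\le\Big(\sum_{y\ne0}\mathrm{Var}\,M(y)\Big)^{1/2}\le\sqrt n .$$
By truncating $G$ and rounding its atoms downwards, we find a measure of the enumerated family whose expected counts are uniformly within $1$ of $M_G$. Therefore
\begin{equation}\label{fit}
\E\sup_{y\ne0}|M_{\hat G}(y)-M_G(y)|\le2\sqrt n+2 .
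\end{equation}
Fix $i$ and $y$ with $1\le|y|\le K$. For $s\in[0,K]$, set
$$R_G(s)=\int|s-\mu_i|^qP_\mu(y)\,dG(\mu),\qquad R(s)=\sum_b\one_{Y_b=y}|s-\mu_{b,i}|^q .$$
The process $Z=R-R_G$ is centered. Since $P_\mu(y)\le e^{-|\mu|}|\mu|^{|y|}$ and $|y|\ge1$, the variances of $Z(s)$ and $Z'(s)$ are at most $C_tn$. From $\sup|Z|\le|Z(0)|+\int_0^K|Z'|$, we get $\E\sup|Z|\le C_t\sqrt n$.

Next we compare $R_{\hat G}$ with $R_G$. Polynomials multiplied by $e^{-x/2}$ are dense in $C_0([0,\infty))$. The functions $|s-x|^qe^{-x/2}$, for $s\in[0,K]$ and $q\in[1,t]$, form a compact subset of this space. So, given $\e>0$, there is a finite list of polynomials such that each $|s-x|^q$ is within $\e e^{x/2}$ of one of them on $[0,\infty)$. For $G'\in\{G,\hat G\}$, with $e_i$ the $i$th unit vector,
$$\int\mu_i^mP_\mu(y)\,dG'=\frac{(y_i+m)!}{y_i!}M_{G'}(y+me_i),\qquad\int e^{|\mu|/2}P_\mu(y)\,dG'=2^{|y|}\int P_{\mu/2}(y)\,dG'\le2^Kn .$$
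With (\ref{fit}), this gives $\E\sup_s|R_{\hat G}-R_G|\le2^{K+1}\e n+C_{t,\e}\sqrt n$.

As $\hat\rho_i(y)$ minimizes $R_{\hat G}$, every rule $\rho$ satisfies
$$R(\hat\rho_i(y))\le R_G(\rho_i(y))+\sup|Z|+2\sup|R_{\hat G}-R_G| .$$
All rules have the same loss on empty blocks. We sum over the finitely many $y$ and over the cells $i$ of the core. The expectation of $\sum_{b,i}\one_{|Y_b|\le K}|\hat\rho_i(Y_b)-\mu_{b,i}|^q$ thus exceeds the same quantity for $\rho$ by at most $n\,\omega_t(n)$. Here $\omega_t(n)$ depends only on $t,d,n$ and tends to $0$ as $n\to\infty$.

Let $t_n$ be the largest integer $t\in[d+4,\log\log n]$ with $\omega_t(n)\le2^{-t^8}$. It exists for large $n$ and tends to infinity. To return to integrals, we multiply by $n_2^{-q}(2^{-t^6}h)^{d(1-q)}$. The remainder becomes at most $2^{t+dt^7-t^8}(nh^d)^{1-q}\le2^{-t^2}(nh^d)^{1-q}$. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{upper}}

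We may assume $C^*<\infty$. For $Q\in\D_j$, put
$$\mu_Q=n_2\int_Qf,\qquad\beta_Q=n_2\int f\Psi_Q,\qquad s_Q=\sqrt{1+\mu_Q}\,\log(3+\mu_Q),$$
and let $O_j=\sum_{Q\in\D_j}\min(|\beta_Q|,s_Q)^q$. Note that $|\beta_Q|\le\mu_Q$ and $s_Q\ge1$. We first study the pilot, one level at a time.

\begin{Lemma}\label{level}
If $C_0$ is large enough, then for all $q>1$, $j\ge0$ and all integers $\tau\ge\tau_j^0$,
$$\E\sum_{Q\in\D_j}|\tilde\beta_Q-\beta_Q|^q\le C\big(\tau^{q/2}O_j+ne^{-\tau/2}+e^{-2\tau_j^0}\big).$$
\end{Lemma}

\begin{proof}
We drop the index $Q$ and put $\xi=\hat\beta-\beta$. Since $|\hat\beta|\le N$, a cube retained at $\tau'$ has $N>C_0^2(\tau'+\log^2(2+N))$. Call it \emph{false} at $\tau'$ if, in addition, $|\beta|\le\eta(\tau',N)/2$. In that case $|\xi|>\eta(\tau',N)/2$. We claim that, for $\tau'\geq1$ and $m\geq1$,
\begin{equation}\label{false}
\P(\text{false at }\tau')\le\mu e^{-3\tau'},\qquad\E\big[|\xi|^m\one_{\text{false at }\tau'}\big]\le C_m\,\mu e^{-3\tau'}.
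\end{equation}
If $\mu\le1$, this follows from $N>C_0^2\tau'$, $|\xi|\le N+1$ and $\P(N=l)\le\mu/l!$ for $l\ge1$. If $\mu>1$, put $v=\tau'+\log^2(2+\mu)$. A false cube with $N<\mu/2$ can occur only if $\mu>2C_0^2\tau'$, and then $e^{-\mu/8}\le e^{-6v}/2$. A false cube with $N\ge\mu/2$ has $N\ge C_0^2v/4$ and $|\xi|\ge(C_0/16)(\sqrt{\mu v}+v)$. By Bernstein's inequality in each coordinate, this has probability at most $e^{-6v}/2$. The Cauchy--Schwarz inequality now gives (\ref{false}). We distinguish three kinds of cubes.

\emph{Cubes retained at $\hat\tau_j$ and not false.} They satisfy $|\beta|>1$ and $N<|\beta|^2$, so there are at most $O_j$ of them. Consider a cube with $|\beta|>1$. If $|\beta|^2\ge\mu/2$, then $\E|\xi|^q\le C\min(|\beta|,s)^q$. Otherwise $N<|\beta|^2$ forces $N<\mu/2$, and the expected loss on this event is at most $(2\mu)^qe^{-\mu/8}\le C$. The total contribution is at most $CO_j$.

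\emph{Cubes false at $\hat\tau_j$.} Let $Z_0(\tau')$ be the number of cubes false at $\tau'$, and $Z(\tau')$ the sum of their $|\xi|^q$. Both are sums of independent terms. By (\ref{false}), their means and variances are at most $C_1ne^{-3\tau'}$, and $\E Z_0(\tau')\le ne^{-\tau'}/4$. Put
$$V=\sum_{\tau'\ge\tau_j^0}\Big[\big(Z_0(\tau')-ne^{-\tau'}/2\big)_++\big(Z(\tau')-(C_1+1)ne^{-\tau'}\big)_+\Big].$$
The inequality $\E(X-\E X-y)_+\le\mathrm{Var}(X)/y$ gives $\E V\le Ce^{-2\tau_j^0}$. If $\hat\tau_j<\infty$, its definition yields
$$ne^{-\hat\tau_j}\le O_j+Z_0(\hat\tau_j)\le O_j+ne^{-\hat\tau_j}/2+V.$$
Hence $Z(\hat\tau_j)\le C(O_j+V)$.

\emph{Cubes not retained at $\hat\tau_j$.} Let $\tau_Q$ be the smallest integer, at least $\tau$, at which $Q$ is not retained. Then $|\beta|\le\eta(\tau_Q,N)+|\xi|$. If $\tau_Q=\tau$ or $\tau_Q\le\log^2(2+N)$, we have $\eta(\tau_Q,N)\le2\eta(\tau,N)$. Otherwise $\eta(\tau_Q,N)\le Ce^{\sqrt{\tau_Q}}$. In all cases,
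$$|\beta|^q\le C\min\big(|\beta|,2\eta(\tau,N)+|\xi|\big)^q+Ce^{q\sqrt{\tau_Q}}\one_{\tau_Q>\tau}.$$
The first term has expectation at most $C\tau^{q/2}\min(|\beta|,s)^q$. A cube of the present kind with $\tau_Q=l>\tau$ is retained at $l-1$, and $\tau_j^0\le l-1<\hat\tau_j$. So there are fewer than $ne^{-(l-1)}$ such cubes, and the second terms sum to at most $Cne^{-\tau/2}$.
\end{proof}

Put $x_j=2^{-j}/a$, and define $j_*$ by $1\le x_{j_*}<2$. Both $j_*$ and $j_n-j_*$ are of order $\log n$, and $2^{jd}/n=\delta x_j^{-d}$. By (\ref{equiv}) and (\ref{whitney}), $(\sum_{Q\in\D_j}|\beta_Q|^p)^{1/p}\le Cn^{1/p}x_j^{\al+d/p'}$. H\"older's inequality then gives, for finite $\ga\in[0,p]$,
\begin{equation}\label{holder}
\sum_{Q\in\D_j}|\beta_Q|^\ga\mu_Q^{1-\ga/p}\le Cn\,x_j^{\ga(\al+d/p')}.
\end{equation}
At $\ga=\ga_0:=d(q-1)/(\al+d/p')$, the power of $x_j$ is $d(q-1)$, and
\begin{equation}\label{gamma}
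1-\ga/p<q-\ga<2(1-\ga/p).
\end{equation}
Indeed, the first inequality is equivalent to $\al>0$ and the second to the upper bound in (\ref{tail}). They force $\ga<\min(p,q)$, and they remain true for $\ga$ near $\ga_0$. For such $\ga$,
$$\min(|\beta_Q|,s_Q)^q\le|\beta_Q|^\ga\min(\mu_Q,s_Q)^{q-\ga}\le C|\beta_Q|^\ga\mu_Q^{1-\ga/p}\min(\mu_Q,1/\mu_Q)^c .$$
We take $\ga>\ga_0$ if $x_j<1$ and $\ga<\ga_0$ otherwise. For every $\Lambda\ge1$, we obtain
\begin{equation}\label{decay}
x_j^{-d(q-1)}\sum_{Q\in\D_j:\ \mu_Q\notin(1/\Lambda,\Lambda)}\min(|\beta_Q|,s_Q)^q\le Cn\,\L\Lambda_j,\qquad\L\Lambda_j:=\Lambda^{-c}\,2^{-c|j-j_*|}.
\end{equation}
The choice $\Lambda=1$ bounds the whole of $O_j$. Finally, with $\e_n=n_1/n_2\in[1/t,2/t]$, we define
$$E_j=\sum_{Q\in\D_j}e^{-\e_n\mu_Q}|\beta_Q|^2 .$$

\begin{Lemma}\label{pilot}
For every $q$ satisfying (\ref{tail}), $\sup_{f\in\F}\E\|\hat f-f\|_q^q\le C\delta^{q-1}$. This risk is $o(\delta^{q-1})$ uniformly over the $f\in\F$ such that $E_j\le4n/t$ for all $|j-j_*|\le t/5$.
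\end{Lemma}

\begin{proof}
The function $\hat f$ is the $\L_q$-projection of $\hat f^0$ on the convex set $\{g\ge0,\int g\le1\}$. Indeed, $\hat f^0-\hat f\le u$ with equality on $\{\hat f>0\}$, and $u=0$ unless $\int\hat f=1$; this is the optimality condition. The set contains $f$, so it suffices to bound the risk of $\hat f^0$.

Condition (\ref{tail}) implies $(q-2)\al<d/p'$, that is $1/n=o(\delta^{q-1})$. Also $1/n=o(\delta)$. The risk of the term in $\Pi_0$ is at most $C(n^{1-q}+n^{-q/2})=o(\delta^{q-1})$. For the other terms we use Minkowski's inequality, (\ref{equiv}) and Lemma \ref{level}. The remainders of that lemma contribute $C\sum_j\big((2^{jd}/n)^{q-1}e^{-2\tau_j^0}/n\big)^{1/q}=O(n^{-1/q})$. So, for any integers $\tau_j\ge\tau_j^0$,
$$\big(\delta^{1-q}\E\|\hat f^0-f\|_q^q\big)^{1/q}\le o(1)+C\sum_{j\ge0}\Big[x_j^{-d(q-1)}\big(\tau_j^{q/2}O_j/n+e^{-\tau_j/2}\big)\Big]^{1/q}.$$
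With $\tau_j=1+(j-j_*)^2$, (\ref{decay}) bounds the $j$th term by $C2^{-c|j-j_*|}$. This proves the first claim.

For the second, it remains to treat each fixed value of $j-j_*$. There are at most $\Lambda n$ cubes with $\mu_Q\in(1/\Lambda,\Lambda)$. By the Cauchy--Schwarz inequality, their contribution to $O_j$ is at most $\Lambda^{q-1}(\Lambda ne^\Lambda E_j)^{1/2}=o(n)$. As $\Lambda$ is arbitrary in (\ref{decay}), $O_j=o(n)$. Since $\tau_j^0=1$ at these levels, we conclude by taking for $\tau_j$ an arbitrarily large constant.
\end{proof}

The pilot does not depend on $q$, and (\ref{tail}) is an open condition. So Lemma \ref{pilot} also applies to some $\tilde q>q$, which we now fix.

We turn to Step 3. Fix $J$ such that $x:=x_J\in[2^{-t},2^t]$, and fix $U$. The estimates below are uniform in $J$ and $U$. We change variables by setting $\la=n_2a^df(U+a\,\cdot)$, so that
$$\int\la\le n,\qquad[\la]\le n^{1/p}.$$
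Blocks now have side $H=2^{t^3}x$, cells have side $\ell=2^{-t^6}x$, and cores are at distance $w=2^{-t^2}H$ from the boundaries. Let $\la_b$ be the restriction of $\la$ to block $b$, translated to $A=[0,H)^d$. Put $m_b=\int\la_b$, and call $b$ \emph{light} if $m_b\le2K$. Let $\chi$ be a smooth function with values in $[0,1]$ whose derivatives of order $i$ are $O(w^{-i})$. We choose it equal to $1$ at distance at least $3w/4$ from the complement of $A$, and to $0$ at distance at most $w/2$. The next lemma shows that cutting costs nothing.

\begin{Lemma}\label{cut}
Uniformly in $u$,
$$\Big(\sum_{b\ \mathrm{light}}\|\Delta_u^r(\chi\la_b)\|_p^p\Big)^{1/p}\le(1+o(1))\,n^{1/p}|u|^\al.$$
\end{Lemma}

\begin{proof}
Let $\chi_b$ be the translate of $\chi$ to block $b$. Put $s=2^{-t}w$ and $e=\la-\zeta_s*\la$. Note that
$$s^{-d/p'}\Big(\sum_{b\ \mathrm{light}}m_b^p\Big)^{1/p}\le(2K/s^d)^{1/p'}n^{1/p}\le2^{Ct^2}n^{1/p},\qquad\text{whereas}\quad w\ge2^{t^3-2t^2}.$$
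Assume first that $|u|\le w/(8r)$. By Leibniz's formula,
$$\Delta_u^r(\chi_b\la)=\sum_{i=0}^r\binom ri\,\Delta_u^i\chi_b\cdot(\Delta_u^{r-i}\la)(\cdot+iu).$$
The terms attached to different blocks have disjoint supports. They involve $\la$ only at points of block $b$ at distance at least $w/4$ from its boundary. The terms with $i=0$ contribute at most $\|\Delta_u^r\la\|_p\le n^{1/p}|u|^\al$.

For $i\ge1$, we have $|\Delta_u^i\chi_b|\le C(|u|/w)^i$, and we split $\la=e+\zeta_s*\la$. By (\ref{smooth}) with $m=r-i$ and $\al'=(\al-i)_+$, the contribution of $e$ is at most
$$Cn^{1/p}(|u|/w)^i|u|^{\al'}s^{\al-\al'}\le Cn^{1/p}|u|^\al(s/w)^{\min(\al,1)}.$$
On the relevant part of block $b$, $\zeta_s*\la$ depends only on the restriction of $\la$ to this block. There, Young's inequality bounds the $\L_p$-norm of $\Delta_u^{r-i}\zeta_s*\la$ by $C(|u|/s)^{r-i}s^{-d/p'}m_b$. The contribution of $\zeta_s*\la$ is thus at most
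$$C(|u|/w)^r2^{rt}2^{Ct^2}n^{1/p}\le n^{1/p}|u|^\al w^{-\al}2^{Ct^2}.$$
Both contributions are $o(n^{1/p}|u|^\al)$.

If $|u|>w/(8r)$, we use $\|\Delta_u^r(\chi_b\la)\|_p\le2^r\|\chi_b\la\|_p$ and the same splitting. The left-hand side is then at most $Cn^{1/p}(s^\al+2^{Ct^2})=o(n^{1/p}w^\al)$.
\end{proof}

By Lemma \ref{cut}, there are deterministic numbers $\vartheta=\vartheta_n\le1$, tending to $1$, with the following property. Put $\sigma=2^{-t^5}$ and, for light $b$,
$$g_b=\vartheta\,\varphi_\sigma*(\chi\la_b).$$
Then $\sum_b\int g_b\le n$ and $(\sum_b\|\Delta_u^rg_b\|_p^p)^{1/p}\le n^{1/p}|u|^\al$ for all $u$. Moreover $0\le g_b\le\Gamma\one_A$, with $\Gamma=CK\sigma^{-d}$.

\begin{Lemma}\label{rule}
Let $\cN_b$ be a Poisson process with intensity $g_b$. There is an estimator $T$ with $0\le T\le\Gamma\one_A$ and $T(\emptyset)=0$ such that
$$\sum_{b\ \mathrm{light}}\E\|T(\cN_b)-g_b\|_q^q\le C^*n+1.$$
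\end{Lemma}

\begin{proof}
For any such $T$, the term of index $b$ is at most $(\Gamma^q|A|+\Gamma^{q-1})\int g_b$. So we can choose a finite set $I$ of light blocks outside which the sum is at most $1/3$, whatever $T$ is. Consider the uniform prior on the list formed by $(g_b)_{b\in I}$ and $M$ copies of the zero function. It is admissible at level $n/(|I|+M)$. By (\ref{const}), some $T$ satisfies
$$\sum_{b\in I}\E\|T(\cN_b)-g_b\|_q^q+M\|T(\emptyset)\|_q^q\le C^*n+1/3,$$
and we may truncate it to $[0,\Gamma\one_A]$. As $M\to\infty$, $\|T(\emptyset)\|_q\to0$. For $M$ large, replacing $T(\emptyset)$ by $0$ therefore changes the sum over $I$ by at most $1/3$.
\end{proof}

\begin{Lemma}\label{block}
Uniformly over $f\in\F$ and over the fixed $J$ with $x_J\in[2^{-t},2^t]$,
$$\E\|\check f_J-f\|_q^q\le(C^*+o(1))\,\delta^{q-1}.$$
\end{Lemma}

\begin{proof}
\emph{Outside $\cS$.} A given point lies outside the cores with probability at most $2d\,2^{-t^2}$, and the pilot is independent of $U$. By Lemma \ref{pilot}, these points contribute $o(\delta^{q-1})$. In the original units, the blocks with $|Y_b|>K$ have expected total volume at most $n(2^{t^3}h)^d/K=2^{-t^2}x^d/\delta$. By H\"older's inequality and Lemma \ref{pilot} for $\tilde q$, they contribute at most
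$$C\delta^{(\tilde q-1)q/\tilde q}\big(2^{-t^2}x^d/\delta\big)^{1-q/\tilde q}=o(\delta^{q-1}).$$

\emph{Discretization.} We now fix $U$ and use the rescaled units. A loss $\Xi$ in these units equals $(1+o(1))\delta^{q-1}\Xi/n$ in the original ones. Put $\omega_b=1$ if $b$ is light, and $\omega_b=e^{-m_b/8}$ otherwise. Then $\P(|Y_b|\le K)\le\omega_b$, and $\omega_bm_b^m\le CK^q$ for $0\le m\le q$. We claim that
\begin{equation}\label{transl}
\sup_{|v|\le\sigma}\sum_b\omega_b\|\la_b(\cdot+v)-\la_b\|_q^q=o(n).
\end{equation}
Let $\Pi$ be the piecewise polynomial projection on the subcubes of $A$ of side $s=2^{-t^4}x$. Inequality (\ref{holder}) holds for the translated grid as well. Take $\ga>\ga_0$ satisfying (\ref{gamma}). For a dyadic subcube $Q$ of block $b$,
$$\omega_b|\beta_Q|^q\le\omega_b|\beta_Q|^\ga\mu_Q^{q-\ga}\le CK^q|\beta_Q|^\ga\mu_Q^{1-\ga/p}.$$
Summing over the levels finer than $s$, with (\ref{equiv}) and Minkowski's inequality, gives
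$$\sum_b\omega_b\|\la_b-\Pi\la_b\|_q^q\le CK^qs^cn=o(n).$$
On a cube $Q$ of side $s$, $\Pi\la_b$ is a polynomial bounded by $C\mu_Q/s^d$. Hence, jumps included,
$$\|\Pi\la_b(\cdot+v)-\Pi\la_b\|_q^q\le C(\sigma/s)s^{-d(q-1)}m_b^q.$$
The weighted sum of these terms is at most $2^{-t^5+Ct^4}n$, which proves (\ref{transl}). Let $\bar\la_b$ be the cell average of $\la_b$. By Jensen's inequality, (\ref{transl}) implies
\begin{equation}\label{disc}
\sum_b\omega_b\|\bar\la_b-\la_b\|_q^q=o(n),\qquad\sum_b\omega_b\|\varphi_\sigma*\la_b-\la_b\|_q^q=o(n).
\end{equation}
The remainder in Theorem \ref{oracle} is $2^{-t^2}x^{-d(q-1)}\delta^{q-1}=o(\delta^{q-1})$. In view of that theorem and of the first part of (\ref{disc}), it suffices to find a rule $\rho$ such that
\begin{equation}\label{goal}
\sum_b\E\Big[\one_{|Y_b|\le K}\int_{\mathrm{core}}|\la_\rho(Y_b)-\bar\la_b|^q\Big]\le(C^*+o(1))n ,
\end{equation}
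where $\la_\rho(y)$ equals $\rho_i(y)/\ell^d$ on the $i$th cell.

\emph{A good rule.} Given $y$, place $y_i$ independent uniform points in the $i$th cell of $A$. Keep a point located at $z$ with probability $\vartheta\chi(z)$, and move it by an independent vector of law $\varphi_\sigma$. Apply the estimator $T$ of Lemma \ref{rule} to the result. Let $\rho_i(y)$ be the expected integral of $T/\vartheta$ over the $i$th cell. This is a rule, because $T(\emptyset)=0$ and $\Gamma\ell^d/\vartheta\le K$.

When $y=Y_b$, the simulated points form a Poisson process $\bar\cN_b$ with intensity $\bar g_b=\vartheta\varphi_\sigma*(\chi\bar\la_b)$. The map $z\mapsto\chi(z)\varphi_\sigma(\cdot-z)$ is $(C/\sigma)$-Lipschitz with values in $\L_1$. So, for light $b$, $\|\bar g_b-g_b\|_1\le C(\ell/\sigma)m_b$. The loss of $T$ is bounded by $\Gamma^qH^d$, and $\Gamma^qH^d\ell/\sigma\le2^{Ct^5-t^6}$. The total variation bound and Lemma \ref{rule} give
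$$\sum_{b\ \mathrm{light}}\E\|T(\bar\cN_b)-g_b\|_q^q\le C^*n+o(n).$$
On the core, $g_b/\vartheta=\varphi_\sigma*\la_b$. The second part of (\ref{disc}) and Minkowski's inequality then yield
$$\sum_{b\ \mathrm{light}}\E\int_{\mathrm{core}}|T(\bar\cN_b)/\vartheta-\la_b|^q\le(C^*+o(1))n .$$
Averaging over the simulation and over each cell can only decrease the left-hand side. This bounds the light blocks in (\ref{goal}). The other blocks contribute at most
$$C\ell^{-d(q-1)}\sum_{m_b>2K}e^{-m_b/8}(kK^q+m_b^q)\le2^{Ct^6}e^{-K/8}n=o(n).\qedhere$$
\end{proof}

We can now conclude. The variable $W_j$ is a sum of independent terms bounded by $1$, whose variances sum to at most $n$, and $\E W_j=\e_n^2E_j/2$. By Bernstein's inequality, outside an event of probability $Cj_ne^{-cn^{1/3}}$, we have $|W_j-\E W_j|\le n^{2/3}$ for all $j\le j_n$. For large $n$ it follows that
$$E_j\le4n/t\quad\text{for }J<j\le j_n,\qquad\text{and}\qquad E_J\ge n/(4t)\quad\text{unless }J=0 .$$
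Since $|\beta_Q|\le\mu_Q$, inequality (\ref{holder}) with $\ga=1$ gives $E_j\le Ctn\,x_j^{\al+d/p'}$. Hence $x_J\ge t^{-C}\ge2^{-t}$.

We condition on the first subsample, which fixes $J$. Let $\Theta$ be the radius used in Step 4, so that $\Theta^q=(2^{t/2}/x_J)^{d(q-1)}\delta^{q-1}$.

If $x_J\le2^{t/4}$, then $\Theta^q/\delta^{q-1}\to\infty$. When the safeguard acts and $\|\hat f-f\|_q\le\Theta/2$, we have $\|\hat f-f\|_q\le\|\check f_J-f\|_q$. Therefore
$$\|\tilde f_n-f\|_q^q\le\|\check f_J-f\|_q^q+\|\hat f-f\|_q^q\,\one_{\|\hat f-f\|_q>\Theta/2}.$$
Put $\theta=(\tilde q-1)/(q-1)>1$. Since $\|\hat f-f\|_1\le2$, interpolation gives $\|\hat f-f\|_q^{q\theta}\le C\|\hat f-f\|_{\tilde q}^{\tilde q}$. By Lemma \ref{pilot}, $\delta^{1-q}\|\hat f-f\|_q^q$ has a bounded moment of order $\theta$. The last term thus has expectation $o(\delta^{q-1})$, and Lemma \ref{block} applies to the first.

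If $x_J>2^{t/4}$, then $J<j_*-t/5$ for large $n$. By the second part of Lemma \ref{pilot}, the pilot has risk $o(\delta^{q-1})$. When $x_J\le2^t$, we bound the loss of $\tilde f_n$ by the sum of those of $\check f_J$ and $\hat f$, and apply Lemma \ref{block}. When $x_J>2^t$, we have $\|\tilde f_n-\hat f\|_q^q\le\Theta^q=o(\delta^{q-1})$.

On the exceptional event for the $W_j$, the conditional risk is at most $2^{Ct}$, because $\|\tilde f_n-\hat f\|_q\le\Theta$ and $J\le j_n$. The exception in Step 0 has probability at most $e^{-cn/t^2}$ and loss $\|f\|_q^q\le C$. Both are negligible. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{lower}}

Let $\pi$ be admissible at level $m$, with atoms bounded by $\Gamma\ge1$, and let $\e\in(0,1/3)$. Draw $g_1,\dots,g_M$ independently from $\pi$, with $M=\lfloor(1-\e)n/m\rfloor$. Put
$$\la=\la_0+\sum_{b=1}^Mg_b(\cdot-z_b).$$
The $z_b$ are fixed points, far apart from each other. The function $\la_0$ is a deterministic multiple of a translate of $\varphi_s$, supported away from the other terms. Its mass is chosen so that $\E\int\la=n_*:=(1+3\e)n$, and $s$ is so large that $\la_0\le1$ and $[\la_0]\le\e n^{1/p}$.

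Let $\Omega$ be the event on which $\mu:=\int\la\ge(1+2\e)n$ and each atom has empirical frequency at most $(1-\e)^{-1}$ times its probability. By the law of large numbers, $\P(\Omega)\to1$. On $\Omega$, we claim that $[\la-\la_0]\le n^{1/p}$. Fix $u_0$ so large that $2^rM^{1/p}\max_g\|g\|_p\le n^{1/p}u_0^\al$, the maximum being over the atoms. This handles $|u|\ge u_0$. For $|u|<u_0$, the differences of the $M$ terms have disjoint supports when the $z_b$ are far enough apart, and admissibility gives the claim. Therefore, on $\Omega$, the density $f=\la(\cdot/a)/(\mu a^d)$ satisfies
$$[f]=Ln^{1/p'}[\la]/\mu\le L(1+\e)n/\mu\le L .$$

Let $\phi_n$ be an estimator with maximal risk $R_n$ on $\F$, and let $\cN$ be a Poisson process with intensity $\la$. If $\cN$ has at least $n$ points, choose $n$ of them at random and multiply them by $a$. Given $\la$, they form an $n$-sample of $f$. Apply $\phi_n$ to this sample, and set $T=n_*a^d\phi_n(a\,\cdot)$. Otherwise set $T=0$. In the first case,
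$$T-\la=n_*a^d(\phi_n-f)(a\,\cdot)+(n_*/\mu-1)\la .$$
We have $\|\la\|_q^q=O(n)$, and $n_*/\mu$ tends to $1$ in probability and is bounded on $\Omega$. Now truncate $T$ to $[0,\Gamma]$ on $M$ disjoint translates of a cube that supports all the atoms, one around each $z_b$, and replace it by $\la_0$ elsewhere. This does not increase the loss and makes it $O(n)$ on every event. The events $\Omega^c$ and $\{|\cN|<n\}$ then contribute $o(n)$.

The pairs formed by $g_b$ and the restriction of $\cN$ to the $b$th cube are independent. So the Bayes risk of any estimator is at least $MB(\pi)$, and
$$MB(\pi)\le\Big[\big((1+3\e)^qn\,\delta^{1-q}R_n\big)^{1/q}+o(n^{1/q})\Big]^q+o(n).$$
Letting $n\to\infty$, then $\e\to0$, and taking the supremum over $(\pi,m)$ gives $\liminf\delta^{1-q}R_n\ge C^*$.

Applied to the pilot, this inequality and Lemma \ref{pilot} show that $C^*<\infty$. Let $g\neq0$ be a multiple of $\varphi$ with $[g]\le1$. The uniform prior on $\{0,g\}$ is admissible at level $\max(1,\int g)$. Its Bayes risk is positive, because $\cN$ can be empty under both atoms. So $C^*>0$, and Theorem \ref{upper} completes the proof. \hfill$\blacksquare$

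\subsection{Proof of Theorem \ref{kernel}}

Suppose that, along a subsequence, some kernels have maximal risk at most $(C^*+o(1))\delta$. Write them as $a^{-d}\kappa_n(\cdot/a)$. If $\la=na^df(a\,\cdot)$, the risk at $f$, divided by $\delta$, equals
$$n^{-1}\|\kappa_n*\la-\la\|_2^2+\|\kappa_n\|_2^2-n^{-2}\|\kappa_n*\la\|_2^2 .$$
Let $g\ge0$ be bounded and compactly supported, with $[g]\le1$ and $\int g>0$. Take for $\la$ the sum of $\lfloor n/\int g\rfloor$ distant translates of $g$, completed to mass $n$ by a smaller multiple of one more translate. As in the previous proof, $f\in\F$. We let the distances tend to infinity and use $\|\kappa_n*\la\|_2^2\le2\|\kappa_n*\la-\la\|_2^2+2n\|g\|_\infty$. This gives
$$(1-o(1))\frac{\|\kappa_n*g-g\|_2^2}{\int g}+\|\kappa_n\|_2^2\le C^*+o(1).$$
So $\kappa_n$ has a weak limit point $\kappa\in\L_2$. For all such $g$, and $\cN$ Poisson with intensity $g$,
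\begin{equation}\label{lin}
\E\|\kappa*\cN-g\|_2^2=\|\kappa*g-g\|_2^2+\|\kappa\|_2^2\int g\le C^*\int g .
\end{equation}
Here $\kappa\ne0$, as we see by taking $g=cs^\al\varphi(\cdot/s)$ with $s\to\infty$.

Given $\e>0$, choose an admissible prior with $B(\pi)\ge(C^*-\e)m$, where $m=\E\int\la>0$. Let $T=\E[\la\,|\,\cN]$. By (\ref{lin}) and Pythagoras' theorem, $\E\|\kappa*\cN-T\|_2^2\le\e m$. By convexity, $[T]\le1$.

Fix $u\ne0$. The Fourier transform shows that $\Delta_u^r\kappa\ne0$. So there are a continuous compactly supported $\psi$ and a cube $S$ such that the continuous function $z=\psi*\Delta_u^r\kappa$ is at least $1$ on $S$. These objects do not depend on $\e$, and the constants below may depend on them. With $c_0=\|\psi\|_1|u|^\al$, we have $|\psi*\Delta_u^rT|\le c_0$, and so
$$\E\int\big(|z*\cN|-c_0\big)_+^2\le C\e m .$$
For $\eta>0$, let $A_\eta=\{y:\int_{y-S}\la\ge\eta\}$. Given $\la$ and $y\in A_\eta$, split $\cN$ into two independent Poisson processes, the first carried by $y-S$ and of mean size $\eta$. Whatever the second is, $|z*\cN(y)|\ge c_0+1$ holds on one of two events: the first process is empty, or it has at least $2c_0+2$ points. Both have probability at least some $c(\eta)>0$. Hence
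$$\E|A_\eta|\le C\e m/c(\eta).$$

We finally show that such a prior is too easy. Fix $b\ge1$ and $\ga>0$, and put $e=\la-\zeta_b*\la$. Then $|e|\le Cb^\al$ and $\|e\|_1\le C\int\la$. For $s\le1$,
$$|e(y)|\le Cs^\al+Cs^{-d}\int_{|v-y|\le b}\la(v)\,dv .$$
Choose $s$ so that $Cs^\al\le\ga/2$, and cover the ball of radius $b$ by $I$ translates of $-S$. Then, for some $\eta>0$ that does not depend on $\e$, the set $\{|e|>\ga\}$ is contained in $I$ translates of $A_\eta$, up to a null set. Consequently
$$(C^*-\e)m\le B(\pi)\le\E\|\zeta_b*\cN-\la\|_2^2\le Cb^{-d}m+C\ga m+Cb^{2\al}I\e m/c(\eta).$$
Letting $\e\to0$, then $\ga\to0$ and $b\to\infty$, we get $C^*=0$. This contradicts Theorem \ref{lower}. \hfill$\blacksquare$

\end{document}
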